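\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}\def\F{\mathbb F}\def\E{\mathbb E}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\St{\mathrm{St}}\def\tr{\operatorname{tr}}\def\diag{\operatorname{diag}}
\def\X{\mathfrak X}\def\cS{\mathcal S}\def\cG{\mathcal G}\def\cV{\mathcal V}\def\bchi{\boldsymbol\chi}

\title{Algebraic twists of cusp forms on $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the Hecke eigenvalues of a cusp form on $\GL_n$ do not correlate with Kloosterman sums, or with any other trace function modulo a prime $q$, in sums of length $q^{n/2-\delta}$. This breaks the convexity bound for algebraic twists in every rank.
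\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The subject of the paper}
This paper is about cancellation between the Hecke eigenvalues of a cusp form on $\GL_n$ and exponential sums to a prime modulus.

Let $\pi$ be a cuspidal automorphic representation of $\GL_n$ over $\Q$ with unitary central character, and write $L(s,\pi)=\sum\lambda_\pi(k)k^{-s}$. Let $q$ be a prime and $K$ a function on $\F_q^*$, extended by zero. The model case is the Kloosterman sum
\[
\mathrm{Kl}_2(k)=q^{-1/2}\sum_{x\in\F_q^*}e^{2\pi i(kx+x^{-1})/q}.
\]
Expanding $K$ in Dirichlet characters shows that
\[
L(s,\pi\times K)=\sum_{k\geq1}\lambda_\pi(k)K(k)k^{-s}
\]
is entire. For $n\geq3$ and bounded $K$, the functional equations give the convexity bound $L(\frac12,\pi\times K)\ll q^{n/4+\varepsilon}$. Correspondingly, smooth sums of $\lambda_\pi(k)K(k)$ cancel once their length exceeds $q^{n/2+\varepsilon}$. The problem of algebraic twists is to lower these exponents when $K$ is the trace function of a sheaf of bounded complexity.

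Fouvry, Kowalski and Michel \cite{FKM} solved it for $\GL_2$, reaching length $q^{3/4+\varepsilon}$. Building on Munshi's treatment of characters \cite{Mu}, Kowalski, Lin, Michel and Sawin \cite{KLMS} reached $q^{4/3+\varepsilon}$ for $\GL_3$. Lin, Michel and Sawin \cite{LMS} treated $\GL_3\times\GL_2$ convolutions under conditions on the monodromy of the sheaf. See \cite{LM} for recent work on composite moduli. In general rank, Nelson \cite{Ne} proved subconvexity in the $t$-aspect, and Hu and Nelson \cite{HN} for characters of square conductor. We know of no published result for prime $q$ and general $\pi$ with $n\geq4$.

Our starting point is the work of Erd\'elyi and T\'oth \cite{ET}. They bounded Kloosterman sums over $\GL_n(\F_q)$ by combining Bruhat decompositions with cohomology, in order to equidistribute points of denominator $q$ on expanding horospheres \cite{EBLS}. In doing so they made the generic purity of \cite{FK} explicit for one family. Algebraic twists also lead to families of sums over $\GL_n(\F_q)$, which for $K=\mathrm{Kl}_2$ are built from their sums (see subsection~\ref{ex-kl}). These families seem too complicated to evaluate. We use a positivity property instead, which confines their large values to cosets of proper subgroups.

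\subsection{Statements of the results}
We call a function on the $\F_q$-points of a quasi-projective variety \emph{algebraic of complexity at most $c$} if it is a linear combination, with arbitrary complex coefficients, of at most $c$ trace functions of mixed complexes of complexity at most $c$ in the sense of Sawin \cite{QST}. On the line this includes the trace functions of bounded conductor of \cite{FKM}.

\begin{thm}\label{main}
For every $n\geq3$ there is $\delta=\delta(n)>0$ with the following property. Let $\pi$ be as above, let $q$ be a prime, and let $K$ be an algebraic function on $\F_q^*$ of complexity at most $c$ with $\sum_x|K(x)|^2\leq q$. Then for real $t$
\[
L(\tfrac12+it,\pi\times K)\ll_{\pi,c}(1+|t|)^{A}q^{n/4-\delta},
\]
where $A$ depends only on $\pi$.
\end{thm}

There is no condition on monodromy, and the Ramanujan conjecture is not assumed. Mellin inversion gives the following.

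\begin{cor}\label{sums}
For $V\in C_c^\infty(0,\infty)$ and $X\geq1$,
\[
\sum_k\lambda_\pi(k)K(k)V(k/X)\ll_{\pi,c,V}X^{1/2}q^{n/4-\delta}.
\]
In particular the sum is $O(Xq^{-\delta/2})$ for $X\geq q^{n/2-\delta}$.
\end{cor}

Theorem~\ref{main} follows from a general statement about the values of cusp forms. Let $\X$ be the set of complete flags in $\F_q^n$, and put $d=n(n-1)/2$. The Steinberg representation $\St\subset\C[\X]$ has dimension $q^d$. If $\pi$ is unramified at $q$, each smooth vector $\xi\in\pi_\infty$ gives a cusp form $\Phi_\xi$ on $\GL_n(\R)$ with values in $\St\otimes V_0$ and $L^2$-norm $\asymp\|\xi\|$. Here $V_0$ is a fixed space, equal to $\C$ in level one (see subsection~\ref{sec-forms}).

An operator $a$ on $\C[\X]$ is \emph{algebraic} if its matrix is an algebraic function on $\X\times\X$. We write $\|a\|$ for its operator norm and $\|a\|_2$ for its Hilbert--Schmidt norm.

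\begin{thm}\label{nonconc}
There are $\delta,C>0$, depending only on $n$, such that every algebraic operator $a$ of complexity at most $c$ with $\|a\|\leq1$ and $\|a\|_2^2\leq q^{d-1/2}$ satisfies
\[
\|a\Phi_\xi(g)\|\ll_{\pi,c}q^{-\delta}\|g\|^C\cS(\xi).
\]
Here $\cS$ is a fixed Sobolev norm on $\pi_\infty$.
\end{thm}

\begin{rem}
Thus $\Phi_\xi(g)$ is nearly orthogonal to every algebraically defined subspace of small relative dimension. Algebraicity is essential, as the projection onto $\Phi_\xi(g)$ itself shows. The proof gives a very small $\delta$, which we do not compute.
\end{rem}

\subsection{The organization of the paper}
Section 2 concerns finite fields only. Its main result says that an algebraic operator has small overlap with its conjugates, except along boundedly many cosets of proper subgroups. Section 3 collects the automorphic estimates.

Section 4 proves Theorem~\ref{nonconc} by induction on the size of $\|a\|_2$. At each step we amplify in the manner of Iwaniec and Sarnak \cite{IS}. The terms with small overlap fall under the induction hypothesis, and the cosets are estimated directly. This scheme is a finite field analogue of the induction by which Shem-Tov and Silberman \cite{SS} exclude concentration on submanifolds.

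Section 5 deduces Theorem~\ref{main}. As in \cite{Ne,HN}, we obtain a product of $n-1$ values of the $L$-function by integrating against Eisenstein series on $\GL_{n-1}$. The new point is that the test vector attached to $K$ generates a small subspace under $\SL_{n-1}(\F_q)$. Section 6 contains examples and questions.

\subsubsection*{Notational conventions.}
We put $m=n-1$ and $\theta=\frac12-\frac1{n^2+1}$. Matrices act on row vectors. The group $N$ is upper unitriangular, $P$ is the stabilizer of $e_n=(0,\dots,0,1)$, and $H=\GL_m$ sits in the upper left corner. For a subspace $S$, the unipotent radical of its stabilizer is $N_S$.

We set $\Gamma=\GL_n(\Z)$ and $G=\GL_n(\R)/\R_+$. An element $g\in G$ is scaled to have $|\det g|=1$, and $\|g\|$ is the larger of the operator norms of $g$ and $g^{-1}$. The symbol $\nabla$ collects the first order left invariant derivatives, and $\E$ denotes a mean value.

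The constant $C$ depends only on $n$. The exponent $A$ and the order of $\cS$ depend only on $\pi$. All three may change from line to line. ``Bounded'' quantities and implied constants may also depend on $c$ and $\varepsilon$. Algebraic functions always have bounded complexity, and $q$ is assumed large.

\section{Operators on the flag variety}

\subsection{Review of cohomology}
We use the following results of Deligne \cite{De} and Sawin \cite[Sections 6 and 7]{QST}. All varieties and morphisms have bounded complexity. This holds, for instance, when they are given by boundedly many polynomials of bounded degree.

\smallskip\noindent\emph{Operations.} Tensor products, pull-backs and direct images with compact support preserve mixedness and bounded complexity. Artin--Schreier and Kummer sheaves have bounded complexity. Hence algebraic functions are stable under sums, products, pull-backs and summation over fibres.

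\smallskip\noindent\emph{Stratification.} The cohomology sheaves of a complex of bounded complexity are lisse on the members of a partition into boundedly many smooth subvarieties of bounded complexity. Their irreducible constituents are bounded in number and in complexity.

\smallskip\noindent\emph{Orthogonality.} A variety $Y$ has $O(q^{\dim Y})$ points, and $\asymp q^{\dim Y}$ points if it is geometrically irreducible. In the latter case let $Y$ be smooth, and let $t,t'$ be the trace functions of geometrically irreducible lisse sheaves of weight $0$ and bounded complexity. Then $\E_Y|t|^2=1+O(q^{-1/2})$, and $\E_Yt\bar t'=O(q^{-1/2})$ unless the sheaves are geometrically isomorphic.

\begin{lem}\label{flat}
Let $f$ be an algebraic function. Its domain is partitioned by boundedly many smooth geometrically irreducible strata $Y$ of bounded complexity such that
\[
\max_Y|f|\ll\E_Y|f|.
\]
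On each stratum $f=\sum c_it_i$, a bounded sum with $\sum|c_i|^2\asymp\E_Y|f|^2$. The $t_i$ come from sheaves as in the orthogonality statement, no two geometrically isomorphic. Moreover $\bar f$ is algebraic.
\end{lem}

\begin{proof}
Take the connected components of a stratification that have a rational point. These are geometrically irreducible. An irreducible lisse sheaf that is not geometrically irreducible is induced from an extension of $\F_q$, so its trace function vanishes. The other constituents may be twisted to weight $0$, and geometrically isomorphic ones have proportional trace functions. This gives the expansion, and orthogonality gives $\sum|c_i|^2\asymp\E|f|^2$.

The $t_i$ are bounded, so $\max|f|^2\ll\E|f|^2\leq\max|f|\cdot\E|f|$. Finally $\bar t_i$ is the trace function of the dual sheaf.
\end{proof}

\subsection{Overlaps of conjugate operators}
The group $\GL_n(\F_q)$ acts on $\C[\X]$ by $(\rho(\gamma)z)(x)=z(x\gamma)$. Products and adjoints of algebraic operators are algebraic. So is the orthogonal projection $\mathrm{pr}_\St$ onto $\St$, since its matrix is constant on each of the $n!$ orbits in $\X\times\X$.

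By a \emph{proper coset} we mean a coset $\gamma J$, where $J\subset\GL_n$ is a connected algebraic subgroup over $\overline\F_q$ that does not contain $\SL_n$.

\begin{pro}\label{overlap}
Let $b$ be an algebraic operator with range in $\St$. Suppose that $\|b\|\leq1$ and $\|b\|_2^2\leq q^h$, where $h\leq d-\frac12$. Put $\kappa=1/(5n^2)$. Then
\[
\|b^*\rho(\gamma)b\|_2^2\leq q^{h-\kappa}
\]
for all $\gamma\in\GL_n(\F_q)$ outside a bounded number of proper cosets.
\end{pro}

\begin{proof}
Put $B=bb^*$, and let $\mathrm{Ad}(\gamma)$ be conjugation by $\rho(\gamma)$. The function
\[
o(\gamma)=\|b^*\rho(\gamma)b\|_2^2=\langle\mathrm{Ad}(\gamma)B,B\rangle
\]
is algebraic, and $0\leq o(\gamma)\leq\|B\|_2^2\leq q^h$. Apply Lemma~\ref{flat} to it, and let $Y$ be a stratum on which it somewhere exceeds $q^{h-\kappa}$. The operator $T=\E_{\gamma\in Y}\mathrm{Ad}(\gamma)$ then satisfies $\langle TB,B\rangle\gg q^{h-\kappa}$. With $k=n^2$, the inequalities of Jensen and Cauchy--Schwarz give
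\begin{equation}\label{walk}
\E_{Y^{2k}}\,o(\gamma_1^{-1}\gamma_2\cdots\gamma_{2k-1}^{-1}\gamma_{2k})=\langle(T^*T)^kB,B\rangle\geq\frac{\langle TB,B\rangle^{2k}}{\|B\|_2^{4k-2}}\gg q^{h-2/5}.
\end{equation}

The closures of the sets $(Y^{-1}Y)^j$ form an increasing chain of irreducible varieties. So the closure $J$ of $(Y^{-1}Y)^k$ is a connected group, and $Y$ lies in a coset of $J$.

Suppose that $J$ is $\SL_n$ or $\GL_n$. Then $\St$ is irreducible under $J(\F_q)$, and Schur's lemma gives
\[
\E_Jo=(\tr B)^2q^{-d}\leq q^{h-1/2}.
\]
By Lemma~\ref{flat} we have $o\ll q^{h-1/2}$ on a dense open subset of $J$ of bounded complexity. The product map $Y^{2k}\to J$ is dominant, so all but a proportion $O(1/q)$ of the points land in this subset. The left side of \eqref{walk} is therefore $O(q^{h-1/2})$, a contradiction.
\end{proof}

\subsection{Degenerate vectors and Bruhat cells}
Write a flag as $x=(x_1\subset\dots\subset x_m)$. For a nonzero row vector $e$ put $Z_e=\{x:e\in x_m\}$. Let $D_e$ be the orthogonal projection onto the span of the spaces $\St^{N_S}$, where $S$ runs over the proper subspaces containing $e$. For a nonzero column vector $e$ we make the dual definitions, with $Z_e=\{x:x_1e=0\}$ and with $S\neq0$, $Se=0$.

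\begin{lem}\label{degenerate}
For $z\in\C[\X]$ we have $\|D_ez\|\leq\|1_{Z_e}z\|+O(q^{-1/2}\|z\|)$.
\end{lem}

\begin{proof}
By symmetry we may take $e=e_n$. It suffices to show that a unit vector in the range of $D_e$ has mass $O(1/q)$ outside $Z_e$.

Let $x^0$ be the flag fixed by $N$, and put $z_0=\sum_{w\in S_n}\mathrm{sgn}(w)\delta_{x^0w}$. The vectors $\rho(u)z_0$ with $u\in N(\F_q)$ form a basis of $\St$ \cite{St}. So each character $\psi$ of $N(\F_q)$ has a single eigenline in $\St$, spanned by
\[
z_\psi=\sum_u\bar\psi(u)\rho(u)z_0.
\]
Let $I$ be the set of simple roots on which $\psi$ is nontrivial. The vector $z_\psi$ vanishes on the cell $x^0wN$ unless $\psi$ is trivial on the stabilizer of $x^0w$, that is, unless $w$ makes every root of $I$ negative. In that case its mass on the cell is $q^{l(w)}q^{2(d-l(w))}$.

The unique shortest such $w$ is the longest element of the Weyl group of $I$. Hence all but a proportion $O(1/q)$ of the mass lies on its cell. If $\psi$ is degenerate, every flag in this cell shares a member with $x^0$, so the cell lies in $Z_e$.

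Now the mass outside $Z_e$ is a $P$-invariant Hermitian form on the range of $D_e$. Its top eigenspace is $P$-stable, so it has nonzero $N_S$-fixed vectors for some $S=\langle e_{k+1},\dots,e_n\rangle$. These form a representation of the product of $\GL_k$ and the mirabolic subgroup of $\GL_{n-k}$.

Every nonzero representation of a general linear or mirabolic group contains an eigenvector of the unitriangular group. Indeed, take a character of the last column that occurs, conjugate it so that it depends only on the entry next to the diagonal, and continue with the next mirabolic subgroup. So the top eigenspace contains some $z_\psi$ with $\psi$ trivial on $N_S$, and the claim follows.
\end{proof}

If $\psi$ is nondegenerate, $z_\psi$ is supported on the big cell, which misses $Z_{e_n}$. In particular $D_e$ has a nonzero kernel in $\St$.

\section{Automorphic estimates}

\subsection{The mass in the cusp}\label{sec-forms}
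After a twist by $|\det|^{it}$, the central character of $\pi$ is trivial on $\R_+$. Let $N_\pi$ be the conductor of $\pi$. Let $V_0\subset\bigotimes_{p\mid N_\pi}\pi_p$ be the space of vectors fixed by the principal congruence subgroup of level $N_\pi$. It contains the newvector $v_0$.

The representation $\pi_q$ is an irreducible unramified principal series. Its vectors of principal level $q$ therefore form a copy of $\C[\X]$. We give $\pi_q$ the invariant norm $\int_{N_H\backslash H}|W|^2$ of its Whittaker model, where $N_H=N\cap H$, and embed $\St$ isometrically in it.

Put $\cV=\St\otimes V_0$. Operators on $\C[\X]$ act on the first factor. A rational matrix $\gamma$ that is integral and invertible at the primes dividing $qN_\pi$ acts unitarily on $\cV$, and we again write $\rho(\gamma)$.

For $w\in\cV$ let $\varphi_{\xi,w}\in\pi$ have components $\xi$ and $w$ and be spherical elsewhere. Define $\Phi_\xi:G\to\cV$ by
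\[
\varphi_{\xi,w}(g)=q^{d/2}\langle w,\Phi_\xi(g)\rangle.
\]
Then $\Phi_\xi(\gamma g)=\rho(\gamma)\Phi_\xi(g)$ for $\gamma\in\Gamma$, and $\int_{\Gamma\backslash G}\|\Phi_\xi\|^2\asymp\|\xi\|^2$.

Let $\mathfrak s(g)$ be the least length of a nonzero vector in $\Z^ng$ or in its dual, and let $\mathcal N(g)=\#\{\gamma\in\Gamma:\|g^{-1}\gamma g\|\leq4\}$.

\begin{lem}\label{cusp}
We have $\|\Phi_\xi(g)\|\ll\|g\|^C\cS(\xi)$ and
\begin{equation}\label{cusp1}
\|\Phi_\xi(g)\|^2\ll q^\varepsilon\mathcal N(g)\,\mathfrak s(g)^n\cS(\xi)^2.
\end{equation}
For a primitive integral row or column vector $e$,
\begin{equation}\label{cusp2}
\|1_{Z_e}\Phi_\xi(g)\|\ll q^{-1/3}(\|g\|\,|e|)^C\cS(\xi).
\end{equation}
\end{lem}

\begin{proof}
Let $\varphi\in\pi$ have as components $\xi$, a unit vector of $V_0$, and a vector $W_q$ of norm at most $1$ and principal level $q^2$. Let $E(g,s)=\sum_{v\neq0}|v|^{-ns}$ be the Epstein series of the unimodular lattice attached to an adelic point $g$. By \cite{JS}, $\int|\varphi|^2E(\cdot,s)$ is an Euler product, up to a gamma factor. At $s=1+\varepsilon$ the places other than $q$ contribute $O(\cS(\xi)^2)$. The factor at $q$ is
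\[
\int_{N(\Q_q)\backslash\GL_n(\Q_q)}|W_q(g)|^21_{\Z_q^n}(e_ng)|\det g|^s\,dg.
\]
At $s=1$ this is $\asymp\|W_q\|^2$, and $|\det g|\leq q^{2d}$ on the support. So at $s=1+\varepsilon$ it is $O(q^{2d\varepsilon})$. Renaming $\varepsilon$, we get for all $r>0$
\begin{equation}\label{mass}
\int_{\mathfrak s\leq r}|\varphi|^2\ll q^\varepsilon r^n\cS(\xi)^2.
\end{equation}

The ball $\{gg':\|g'\|\leq2\}$ covers each point of $\Gamma\backslash G$ at most $\mathcal N(g)\ll\|g\|^C$ times. Sobolev's inequality on this ball gives the first bound. Together with \eqref{mass}, summed over an orthonormal basis of $\cV$, it gives \eqref{cusp1}.

For \eqref{cusp2}, let $\Lambda_x\subset\Z^n$ be the preimage of $x_m$, a sublattice of index $q$. Apply \eqref{mass} to the translate of $\mathrm{pr}_\St\delta_{x^0}$ by $\diag(q,1,\dots,1)\in\GL_n(\Q_q)$. It becomes
\[
\int_{\Gamma\backslash G}\sum_x\|\Phi_\xi(g)(x)\|^2\,dg\ll q^\varepsilon r^n\cS(\xi)^2,
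\]
where $x$ runs over the flags for which $q^{-1/n}\Lambda_xg$ has a nonzero vector of length at most $r$. If $x\in Z_e$ then $e\in\Lambda_x$. So we take $r=2\|g\|\,|e|\,q^{-1/n}$ and use Sobolev's inequality again. Column vectors are treated dually.
\end{proof}

\subsection{Hecke operators of the mirabolic subgroup}
For a prime $\ell$, let $M(\ell)$ be the set of integral $n\times n$ matrices of determinant $\pm\ell$.

Let $\tau$ be a unitary representation of $P(\Z/M\Z)$ in which no group $N_S(\Z)$, with $e_n\in S\neq\Q^n$, fixes a nonzero vector. Consider the square integrable functions on $P(\Z)\backslash G$ with $F(pg)=\tau(p)F(g)$. For $\ell\nmid M$ put
\[
U_\ell F(g)=\ell^{-m/2}\sum_{\alpha\in P(\Z)\backslash(M(\ell)\cap P)}\tau(\alpha)^{-1}F(\alpha g).
\]
The next lemma rests on the fact that an integer has few prime factors, as in K\'atai's argument \cite{Ka}.

\begin{lem}\label{katai}
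Let $F$ be smooth, compactly supported modulo $P(\Z)$, and supported in $|e_ng|\leq T$, where $T\geq2$. For any finitely many complex numbers $x_\ell$,
\[
\Big\|\sum x_\ell U_\ell F\Big\|^2+\Big\|\sum x_\ell U_\ell^*F\Big\|^2\ll\log(MT)\,\big(\|F\|^2+\|\nabla F\|^2\big)\sum|x_\ell|^2.
\]
\end{lem}

\begin{proof}
For $\mu\in\Q_{>0}^m$ let $F_\mu(g)$ be the mean of $F(ug)\exp(-2\pi i\sum\mu_ju_{j,j+1})$ over $u\in N(\R)$. It vanishes unless $M\mu\in\Z^m$.

Expand $F$ in Fourier series one column at a time, as in the Whittaker expansion of a cusp form. A term in which some column has frequency zero is left invariant under some $N_S(\R)$. Its values are then fixed by $N_S(\Z)$, so it vanishes. Parseval's identity and unfolding give
\[
\|F\|^2=\sum_\mu\|F_\mu\|^2,
\]
with the norms on the right taken over $N(\R)\backslash G$.

For $1\leq j\leq m$, let $d_j$ be the diagonal matrix with $\ell$ in place $j$ and $1$ elsewhere. By the Hermite normal form, the cosets in $U_\ell$ are represented by $\ell^{j-1}$ elements of $d_jN(\Z)$ for each $j$. Hence
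\[
\|(U_\ell F)_\mu(g)\|\leq\sum_j\ell^{j-1-m/2}\|F_{\mu^{(j)}}(d_jg)\|,
\]
where $\mu^{(j)}$ arises from $\mu$ by dividing $\mu_j$ by $\ell$ and, if $j>1$, multiplying $\mu_{j-1}$ by $\ell$.

Left translation by $d_j$ multiplies norms on $N(\R)\backslash G$ by $\ell^{(n+1-2j)/2}$. Thus $\|(U_\ell F)_\mu\|\leq\sum_j\|F_{\mu^{(j)}}\|$. The right side vanishes unless $\ell$ divides $k(\mu)=\prod_jM\mu_j$. This holds for every $F$ in our space, so $\|U_\ell\|\leq m$, and by duality
\[
\|U_\ell^*F\|^2\leq m^2\sum_{\ell\mid k(\mu)}\|F_\mu\|^2.
\]

Let $\diag(a_1,\dots,a_n)$ be the Iwasawa component of $g$, and put $\beta=\max_j\mu_ja_j/a_{j+1}$. Differentiating along the simple roots gives $\beta\|F_\mu(g)\|\ll\|(\nabla F)_\mu(g)\|$. On the support we have $\prod_j(a_j/a_{j+1})^j=a_n^{-n}\geq T^{-n}$. Therefore $k(\mu)\leq T^n(M\beta)^d$, and $k(\mu)$ has $O(\log(MT)+\beta^2)$ prime factors. It follows that
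\[
\sum_\ell\|U_\ell^*F\|^2\ll\log(MT)\|F\|^2+\|\nabla F\|^2.
\]
Cauchy--Schwarz now bounds the second sum of the lemma. For the first, note that Hecke operators at different primes commute, so $\langle U_\ell F,U_{\ell'}F\rangle=\langle U_{\ell'}^*F,U_\ell^*F\rangle$ for $\ell\neq\ell'$.
\end{proof}

\subsection{Two facts about Hecke eigenvalues}

\begin{lem}\label{lrs}
For $\ell\nmid qN_\pi$, the operator $F\mapsto\ell^{-m/2}\sum_{\alpha\in\Gamma\backslash M(\ell)}\rho(\alpha)^{-1}F(\alpha g)$ has norm at most $n\ell^\theta$ on the square integrable $\Gamma$-equivariant functions $G\to\cV$.
\end{lem}

\begin{proof}
Every representation in the spectral decomposition contains $\St$ at $q$, and so contains nonzero vectors of $\St\cap\ker D_{e_n}$. As in the last proof, the corresponding automorphic forms are the sums of their Whittaker expansions. Hence the representation is generic. Residual representations of general linear groups are not generic \cite{MW}, so it is unitarily induced from cusp forms. Its Satake parameters at $\ell$ have modulus at most $\ell^\theta$ by \cite{LRS}.
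\end{proof}

The next lemma follows from Jiang's work \cite{Ji}. We include a short proof based on his idea of sieving out powers.

\begin{lem}\label{primes}
For large $L$ we have $\sum_{L<\ell\leq2L}|\lambda_\pi(\ell)|^2\asymp L/\log L$, the sum being over primes.
\end{lem}

\begin{proof}
For $\ell\nmid N_\pi$, give $\ell^k$ the weight $|\sum_i\alpha_{i,\ell}^k|^2\log\ell$, where the $\alpha_{i,\ell}$ are the Satake parameters. Let $\chi$ be a character to a modulus prime to $N_\pi$. On the line $\Re s=1$, the function $L(s,\pi\times\tilde\pi\otimes\chi)$ has no zeros \cite{Sh}. It has no poles there, except a simple one at $s=1$ when $\chi$ is principal \cite{JS}. By the Wiener--Ikehara theorem, the total weight up to $x$ is $\sim x$, and it equidistributes among the invertible residue classes.

For fixed $k\geq2$, the $k$-th powers fill an arbitrarily small proportion of these classes for a suitable modulus. So they have weight $o(x)$. The exponents $k>n^2+1$ together have weight $o(x)$, because $|\alpha_{i,\ell}|\leq\ell^\theta$. Hence the primes have weight $\sim x$.
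\end{proof}

\section{Amplification}

Normalize $\cS(\xi)\leq1$ and write $\Phi=\Phi_\xi$. Let $R\geq2$, and let $f$ be a real smooth function on $G$, supported in $\|g\|\leq R$, with $|f|,|\nabla f|\leq R$. Put
\[
y=\int_Gf(g)\Phi(g)\,dg\in\cV,\qquad\|y\|\ll R^C.
\]
Let $L\geq R$ be a small positive power of $q$, so that every quantity $L^C$ below is less than $q$. The letters $\ell,\ell'$ now denote primes in $(L,2L]$.

For $w\in\cV$ define the Poincar\'e series
\[
\mathcal P_\ell(g)=\ell^{-m/2}\sum_{\alpha\in M(\ell)}f(\alpha g)\rho(\alpha)^{-1}w.
\]
Unfolding, and using that $\Phi$ is a Hecke eigenform, we get
\begin{equation}\label{signal}
\langle\mathcal P_\ell,\Phi\rangle=\lambda_\pi(\ell)\langle w,y\rangle.
\end{equation}

Let $\cG$ be the set of matrices $\gamma=\beta\alpha^{-1}$ with $\alpha\in M(\ell)$, $\beta\in M(\ell')$, $\ell\neq\ell'$ and $\|\gamma\|\leq R^2$. We call $\ell,\ell'$ the primes of $\gamma$. Since $\Z^n\alpha^{-1}=\Z^n+\Z^n\gamma$, the matrix $\gamma$ determines $(\alpha,\beta)$ up to right multiplication by $\Gamma$.

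Put $\tilde f(\gamma)=\int f(g)f(\gamma g)\,dg$. For coefficients $x=(x_\ell)$ and $\mathcal A\subset\cG$, set
\[
\Omega(\mathcal A)=\sum_{\gamma\in\mathcal A}x_\ell\bar x_{\ell'}(\ell\ell')^{-m/2}\tilde f(\gamma)\langle\rho(\gamma)w,w\rangle.
\]
Then
\begin{equation}\label{expand}
\Big\|\sum x_\ell\mathcal P_\ell\Big\|^2=\sum|x_\ell|^2\|\mathcal P_\ell\|^2+\Omega(\cG).
\end{equation}

\subsection{Matrices of small height in a proper coset}
The height of a rational subspace is the length of its primitive Pl\"ucker vector.

\begin{lem}\label{cases}
Let $\Sigma$ be the set of $\gamma\in\cG$ that reduce modulo $q$ into a given proper coset. There is a bounded set $\mathcal E$ of primes such that one of the following holds.
\begin{enumerate}
\item[(a)] Every $\gamma\in\Sigma$ has one of its primes in $\mathcal E$.
\item[(b)] There are nonzero proper subspaces $S,S'\subset\Q^n$ of height at most $L^C$ with $S'\gamma=S$ for all $\gamma\in\Sigma$.
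\item[(c)] For $\ell,\ell'\notin\mathcal E$, only $O(R^CL^{n-2})$ elements of $\Sigma$ have primes $\ell,\ell'$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $J$ be the group of the coset and fix $\gamma_0\in\Sigma$. The matrices $\gamma_0^{-1}\gamma$ with $\gamma\in\Sigma$ reduce into $J$. The $\Q$-algebra $\mathcal D$ that they generate has a basis of words $k_i$ of length at most $n^2$ in them. These words have numerators and denominators at most $L^C$.

\emph{Suppose that $\mathcal D\neq M_n(\Q)$.} The radical of $\mathcal D$ is the kernel of the trace form. If it is nonzero, the span $S$ of the images of its elements is an invariant subspace of height at most $L^C$. Then (b) holds with $S'=S\gamma_0^{-1}$.

Otherwise $\mathcal D$ is semisimple, so it commutes with a nonscalar integral matrix $\Theta$ of size at most $L^C$. Let $p$ be an irreducible factor of the characteristic polynomial of $\Theta$. If $p(\Theta)\neq0$, its kernel gives (b).

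If $p(\Theta)=0$, then $\deg p\geq2$. Let $\mathcal E$ consist of the primes of $\gamma_0$ and the primes in $(L,2L]$ dividing the discriminant of $p$. For $\ell\notin\mathcal E$, the eigenspaces of $\Theta$ modulo $\ell$ have dimension at most $n/2$. Let $\gamma\in\Sigma$ have primes $\ell,\ell'\notin\mathcal E$. Since $\gamma\Theta=(\gamma_0\Theta\gamma_0^{-1})\gamma$, the lattice $\Z^n\gamma$ is $\Theta$-stable at $\ell$ and $\ell'$. It is therefore determined by an invariant line modulo $\ell$ and an invariant hyperplane modulo $\ell'$. There are $O(L^{n/2-1})$ choices for each, and each lattice comes from $O(R^C)$ elements of $\cG$. This gives (c).

\emph{Suppose that $\mathcal D=M_n(\Q)$.} The determinant of the basis $(k_i)$ has a nonzero numerator of size at most $L^C<q$. So the $k_i$ span modulo $q$, and $J$ is irreducible on $\overline\F_q^n$. Let $\mathcal E$ consist of the primes in $(L,2L]$ that divide this numerator or occur in $\gamma_0$ or in the letters of the $k_i$. We show that (a) holds.

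If not, take $\gamma\in\Sigma$ with $\ell\notin\mathcal E$. The matrix $\ell\gamma_0^{-1}\gamma$ is $\ell$-integral and nonzero modulo $\ell$, and the $k_i$ span modulo $\ell$. So some $g=k_i\gamma_0^{-1}\gamma$ has a trace of $\ell$-adic valuation $-1$. Its determinant has valuation $-1$, and all its minors have valuation at least $-1$. By the Newton polygon, one eigenvalue $\lambda_1$ has valuation $-1$ and the others have valuation $0$. Hence the sets
\[
\{\lambda_1/\lambda_i\},\qquad\{\lambda_i/\lambda_j\},\qquad\{\lambda_i/\lambda_1\}\qquad(i,j\geq2)
\]
are disjoint. They remain disjoint modulo a prime above $q$, because after clearing denominators the differences are nonzero algebraic integers of norm at most $L^C$.

Write $\overline\F_q^n=V_1\oplus V'$, where $V_1$ is the $\lambda_1$-eigenline of $g$ and $V'$ is the sum of the other generalized eigenspaces. The Lie algebra $\mathfrak j$ of $J$ is stable under $\mathrm{Ad}(g)$. By the disjointness, it is the sum of its intersections with $\mathrm{Hom}(V_1,V')$, $\mathrm{Hom}(V',V_1)$ and $\mathrm{End}V_1\oplus\mathrm{End}V'$. So $\mathfrak j$ is normalized by the torus $T_1$ that scales $V_1$ and fixes $V'$.

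Let $J'$ be the connected group generated by $J$ and $T_1$. Let $U^+$ and $U^-$ be its intersections with $1+\mathrm{Hom}(V_1,V')$ and $1+\mathrm{Hom}(V',V_1)$. Being $T_1$-stable subgroups, they correspond to linear subspaces. The product of $U^+$, the centralizer of $T_1$ and $U^-$ is dense in $J'$ \cite[Proposition 2.1.8]{CGP}, and the last two factors preserve $V_1$. Irreducibility therefore forces $U^+=1+\mathrm{Hom}(V_1,V')$. Dually $U^-=1+\mathrm{Hom}(V',V_1)$. These two groups generate $\SL_n$.

Thus $\SL_n$ normalizes $\mathfrak j$, so $\mathfrak j$ consists of scalars or contains $\mathfrak{sl}_n$. In the first case $\dim J\leq1$, so $J$ is commutative and cannot be irreducible. In the second case $J\supset\SL_n$. Both are contradictions.
\end{proof}

\subsection{The sum over a parabolic coset}
Fix $C_0$ such that the heights in case (b) are at most $L^{C_0-1}$. Call a primitive integral row or column vector \emph{short} if its length is at most $L^{C_0}$.

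\begin{lem}\label{parabolic}
Suppose that $\|D_ew\|^2\leq\Delta$ for all short $e$. Let $\omega,\omega'$ be nonempty tuples of nonzero proper subspaces of height at most $L^{C_0-1}$. Then
\[
\Omega(\{\gamma\in\cG:\omega'\gamma=\omega\})\ll R^C(\log q)\|x\|^2(\|w\|^2+L^C\Delta).
\]
\end{lem}

\begin{proof}
Attach to each term of $\mathcal P_\ell$ the label $\omega\alpha$, different labels being orthonormal:
\[
\mathcal P_{\ell,\omega}(g)=\ell^{-m/2}\sum_{\alpha\in M(\ell)}f(\alpha g)\rho(\alpha)^{-1}w\otimes\delta_{\omega\alpha}.
\]
The sum to be estimated equals $\sum_{\ell\neq\ell'}x_\ell\bar x_{\ell'}\langle\mathcal P_{\ell,\omega},\mathcal P_{\ell',\omega'}\rangle$. So it suffices to prove the stated bound for $\|\sum x_\ell\mathcal P_{\ell,\omega}\|^2$, for every $x$ and $\omega$. This also controls the terms $\ell=\ell'$.

Let $S$ be the first member of $\omega$, let $\Lambda=S\cap\Z^n$, and let $\mathbf p$ be the Pl\"ucker vector of $\Lambda$. Since $\ell$ is prime, each $\alpha$ is of exactly one of two types. Either $\Lambda\alpha=S\alpha\cap\Z^n$, or $\alpha$ induces an isomorphism $\Z^n/\Lambda\to\Z^n/(S\alpha\cap\Z^n)$. The first type occurs exactly when $\mathbf p\alpha$ is primitive. We bound the two parts of the sum separately.

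For the first type, let $e$ be a shortest vector of $\Lambda$. It is short by Minkowski's theorem. The component $D_ew$ contributes $O(L^C\|x\|^2\Delta)$ trivially, so we may assume that $D_ew=0$.

If $f(\alpha g)\neq0$, then $e\alpha g$ is at most $R^2$ times as long as a shortest vector of the lattice $(S\alpha\cap\Z^n)g$. So $g$ and $\omega\alpha$ leave $O(R^C)$ possibilities for $e\alpha$, and they determine $\pm\mathbf p\alpha$. By Cauchy--Schwarz, we lose only a factor $O(R^C)$ when we refine the label to
\[
(\tilde\omega\alpha,e\alpha),\qquad\tilde\omega=(\omega,\pm\mathbf p).
\]
The new label detects the type. Hence the norm does not decrease if we extend the sum to all $\alpha$ with $e\alpha$ primitive.

Choose a prime $q'\in(q,2q)$. For two terms that are nonzero at the same $g$, the equality $\tilde\omega\alpha=\tilde\omega\beta$ is the vanishing of certain integers of size at most $L^C$. So we may reduce the labels $\tilde\omega\alpha$ modulo $q'$ without changing the norm. Let $\tilde\rho$ be the tensor product of $\rho$ with the permutation representation on the reduced labels.

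The primitive vectors form one orbit under $\Gamma$. The squared norm therefore unfolds to the integral over $P(\Z)\backslash G$ of the squared norm of the component with $e\alpha=e_n$. Choose $\gamma_1\in\Gamma$ with $e\gamma_1=e_n$. That component is $\sum x_\ell U_\ell F$, where
\[
F(g)=\sum_{p\in P(\Z)}f(\gamma_1pg)\,\tilde\rho(\gamma_1p)^{-1}(w\otimes\delta_{\tilde\omega}).
\]
The values of $F$ are annihilated by $D_{e_n}$. By the Chinese remainder theorem, Lemma~\ref{katai} applies with $M=qq'N_\pi$ and $T=R|e|$. At most $O(R^C)$ terms of $F$ are nonzero at any point, so $\|F\|,\|\nabla F\|\ll R^C\|w\|$. This gives the required bound.

For the second type, $\alpha^{-1}$ maps the lattice of integral columns annihilated by $S$ onto the corresponding lattice for $S\alpha$. Let $e$ be a shortest vector of the former lattice, and repeat the argument with the label $\alpha^{-1}e$. After the substitution $g\mapsto{}^tg^{-1}$, the sum runs over the inverses of the elements of $M(\ell)\cap P$. It thus has the form $\sum x_\ell U_\ell^*F$, and Lemma~\ref{katai} applies again.
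\end{proof}

\begin{pro}\label{amp}
Suppose that $\|D_ew\|^2\leq\Delta$ for all short $e$. Suppose also that $|\langle\rho(\gamma)w,w\rangle|\leq\Delta$ for all $\gamma\in\cG$ whose reduction lies outside a bounded number of proper cosets. Then
\[
|\langle w,y\rangle|^2\ll R^C(\log q)^2\big(L^{2\theta-1}\|w\|^2+L^C\Delta\big).
\]
\end{pro}

\begin{proof}
Apply Lemma~\ref{cases} to each coset. Put $x_\ell=0$ on the sets $\mathcal E$, and $x_\ell=\overline{\lambda_\pi(\ell)}$ otherwise. Lemma~\ref{primes} and the bound $|\lambda_\pi(\ell)|\leq n\ell^\theta$ give $\|x\|^2\asymp L/\log L$. By \eqref{signal}, the quantity $\|x\|^4|\langle w,y\rangle|^2$ is at most a constant times \eqref{expand}.

The diagonal part of \eqref{expand} is $O(R^CL^{2\theta}\|x\|^2\|w\|^2)$ by Lemma~\ref{lrs}. Let $\mathcal A$ be the union of the sets $\{\gamma\in\cG:S'\gamma=S\}$ attached to the cosets in case (b). Inclusion--exclusion and Lemma~\ref{parabolic} bound $\Omega(\mathcal A)$.

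The remaining terms are estimated in absolute value. Cosets in case (a) contribute nothing. Those in case (c) contribute
\[
\ll R^CL^{n-2-m}\Big(\sum|x_\ell|\Big)^2\|w\|^2\ll R^C\|x\|^2\|w\|^2.
\]
The matrices outside all the cosets contribute $O(L^C\Delta)$. Dividing by $\|x\|^4$ finishes the proof.
\end{proof}

\subsection{The proof of Theorem~\ref{nonconc}}
We prove the following statement for each $h\leq d-\frac12$.

\smallskip\noindent$(*_h)$ \emph{There are $\delta_h,C_h>0$, depending only on $n$ and $h$, such that $\|ay\|\ll R^{C_h}q^{-\delta_h}$ for all algebraic $a$ with $\|a\|\leq1$ and $\|a\|_2^2\leq q^h$.}

\smallskip
The complexity of $a$ affects only the implied constant. The statement is trivial for $h\leq-1$, since $\|a\|\leq\|a\|_2$. Assume $(*_{h-\kappa})$ with constants $\delta'\leq\frac13$ and $C'$. Put $L=q^{\delta'/C_1}$, with $C_1$ large in terms of $n$. We may assume that $R\leq L$, since otherwise $\|ay\|\ll R^{C+1}/L$.

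Apply Lemma~\ref{flat} to the function $x\mapsto\sum_{x'}|(a^*a)(x,x')|^2$ on $\X$. For each stratum $Y$ put $b_Y=\mathrm{pr}_\St1_Ya^*a$. Then
\[
\|ay\|^2=\sum_Y\langle b_Yy,y\rangle.
\]
If $Y\subset Z_e$ for some short $e$, then \eqref{cusp2} gives
\[
|\langle b_Yy,y\rangle|\leq\|y\|\,\|1_{Z_e}y\|\ll L^Cq^{-1/3}.
\]

Otherwise put $w=b_Yy$. For short $e$, the set $Y\cap Z_e$ contains a proportion $O(1/q)$ of the points of $Y$. So $\|1_{Y\cap Z_e}a^*a\|_2^2\ll q^{h-1}$ by Lemma~\ref{flat}. The induction hypothesis and Lemma~\ref{degenerate} give
\[
\|D_ew\|\ll R^{C+C'}q^{-\delta'}.
\]

By Proposition~\ref{overlap}, the induction hypothesis also applies to the operators $b_Y^*\rho(\gamma)b_Y$ on $\C[\X]$, for $\gamma$ outside boundedly many proper cosets. Their complexity is bounded independently of $\gamma$. For these $\gamma$,
\[
|\langle\rho(\gamma)w,w\rangle|\leq\|b_Y^*\rho(\gamma)b_Yy\|\,\|y\|\ll R^{C+C'}q^{-\delta'}.
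\]
Proposition~\ref{amp} now gives
\[
|\langle b_Yy,y\rangle|^2\ll R^{C+2C'}(\log q)^2\big(L^{2\theta-1}+L^Cq^{-\delta'}\big).
\]
Since $2\theta<1$ and $C_1$ is large, this proves $(*_h)$. We reach $h=d-\frac12$ after $O(n^4)$ steps.

Finally let $f\geq0$ be a bump function of integral $1$ supported within distance $r$ of $g$. We may take $R\ll\|g\|r^{-n^2}$, and $\|y-\Phi(g)\|\ll r\|g\|^C$ by Lemma~\ref{cusp}. Choosing $r$ to be a small negative power of $q$ proves the theorem. \qed

\medskip
We shall use the theorem in integrated form. For $h\in H(\R)$ put $\langle h\rangle=\max(|\det h|,|\det h|^{-1})$.

\begin{cor}\label{restrict}
There is $\delta=\delta(n)>0$ such that for $Q=q^\delta$ and $a$ as in Theorem~\ref{nonconc},
\[
\int_{\SL_m(\Z)\backslash\GL_m^+(\R)}\min(1,Q/\langle h\rangle)^2\,|\langle a\Phi_\xi(h),\Phi_\xi(h)\rangle|\,dh\ll q^{-\delta}\cS(\xi)^2.
\]
\end{cor}

\begin{proof}
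Integrate over a Siegel set with diagonal coordinates $a_1\gg\dots\gg a_m$, and put $T=\max_ia_i^{\pm1}$. The Haar measure has density $\prod_{i<j}a_j/a_i$ with respect to $\prod da_i/a_i$. Counting the entries of $\gamma$ gives $\mathcal N(h)\ll T^m\prod_{i<j}a_i/a_j$, and we have $\mathfrak s(h)^n\ll\langle h\rangle T^{-n}$.

By \eqref{cusp1}, the integrand times the density is $O(q^\varepsilon QT^{-1}\cS(\xi)^2)$. So the range $T\geq q^{6\delta}$ is acceptable. In the remaining range Theorem~\ref{nonconc} suffices, provided $\delta$ is small.
\end{proof}

\section{Twisted $L$-functions}

\subsection{Preliminary reductions}
Write $K=\sum_\chi c(\chi)\chi$, the sum being over all characters modulo $q$. Then $\sum|c(\chi)|^2\ll1$ and
\[
L_K(s):=L(s,\pi\times K)=\sum_\chi c(\chi)L^{(q)}(s,\pi\otimes\chi),
\]
where the superscript removes the Euler factor at $q$.

Put $\sigma_0=n^{-3}$ and let $0\leq\sigma\leq\sigma_0$. The approximate functional equation, orthogonality of characters and the bound $\sum_{k\leq x}|\lambda_\pi(k)|^2\ll x$ give
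\[
\sum_\chi|L^{(q)}(\tfrac12+\sigma+it,\pi\otimes\chi)|^2\ll(q+q^{n/2-n\sigma})q^\varepsilon(1+|t|)^A.
\]
The second term dominates because $n\geq3$. By the functional equation and Cauchy--Schwarz,
\begin{equation}\label{convex}
L_K(\tfrac12+\sigma+it)\ll q^{n/4-n\sigma/2+\varepsilon}(1+|t|)^A\qquad(|\sigma|\leq\sigma_0).
\end{equation}

Apply Lemma~\ref{flat} to $K$, and split off those $t_i$ on the open stratum that are multiples of characters. Each of the other $t_i$ has correlation $O(q^{-1/2})$ with every character, and $K=O(q^{1/2})$ at the boundedly many remaining points. So we may assume that
\[
\text{(I) $K$ is a character,}\qquad\text{or}\qquad\text{(II) $c(\chi)\ll q^{-1/2}$ for all $\chi$.}
\]

For $\bchi=(\chi_1,\dots,\chi_m)$ put $c(\bchi)=\prod c(\chi_j)$. The \emph{class} of $\bchi$ consists of the $q-1$ tuples $\bchi\eta=(\chi_1\eta,\dots,\chi_m\eta)$. Put $\nu=1$ in case (I) and $\nu=q^{1-m}$ in case (II). In both cases
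\begin{equation}\label{classes}
\sum_\eta|c(\bchi\eta)|^2\ll\nu,\qquad\text{and $c$ is supported on $O(1/\nu)$ classes.}
\end{equation}

\subsection{A test vector}
Let $\psi$ be the standard character of $N(\Q)\backslash N(\mathbb A)$, and put $a_q=\diag(q^{-m},\dots,q^{-1})\in H(\Q_q)$. The map $u\mapsto\psi_q(a_qua_q^{-1})$ defines a nondegenerate character of $N(\F_q)$. Let $z\in\St$ be a unit eigenvector for it, with Whittaker function $W_z$. Let $H(q)\subset H(\Z_q)$ be the principal congruence subgroup. The following lemma is a level $q$ analogue of the support property in \cite[Section 3]{HN}.

\begin{lem}\label{support}
The restriction of $W_z$ to $H(\Q_q)$ is supported on $N_H(\Q_q)a_qH(q)$.
\end{lem}

\begin{proof}
Suppose $W_z(h)\neq0$, and let $\mathbf r$ be the last row of $h\in\GL_m(\Q_q)$. Translate on the right by the unipotent matrix with last column $x\in\Z_q^m$. This gives $\psi_q(\mathbf rx)=\psi_q(x_m/q)$ for all $x$, so $q\mathbf r\equiv e_m\pmod q$. After multiplying by $H(q)$ on the right and by $N_H$ on the left, we have $h=\diag(h',q^{-1})$. The next column gives the same congruence for the last row of $q^2h'$, and we continue by induction.
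\end{proof}

Let $B^-\subset H(\F_q)$ be the lower triangular group, of order $\asymp q^d$. By the lemma, the vectors $\rho(b)^{-1}z$ with $b\in B^-$ are orthonormal. Define
\[
v=\sum_{b\in B^-}\prod_{j=1}^mK(b_{jj})\,\rho(b)^{-1}z=\sum_{\bchi}c(\bchi)v_{\bchi},\qquad v_{\bchi}=\sum_{b\in B^-}\bchi(b)\rho(b)^{-1}z.
\]
Let $\mathsf A$ be the positive operator given by
\[
\langle\mathsf Az',z'\rangle=\E_{h\in\SL_m(\F_q)}|\langle\rho(h)v,z'\rangle|^2.
\]

\begin{pro}\label{small}
The operator $\mathsf A$ is algebraic, $\tr\mathsf A\ll q^d$, and $\|\mathsf A\|\ll\nu q^m$.
\end{pro}

\begin{proof}
The function $z$ is a multiple of an additive character on the big cell. So $v$ and $\mathsf A$ arise from $K$ by products, pull-backs and summation. Also $\tr\mathsf A=\|v\|^2\ll q^d$.

The vector $v_{\bchi}$ is a $\bchi$-eigenvector of $B^-$. It lies in the $H(\F_q)$-span of $z$, which is the Gelfand--Graev representation and is multiplicity free. So it generates the unique generic constituent $\sigma_{\bchi}$ of the principal series of $\bchi$. This has dimension at least $q^{m(m-1)/2}=q^{d-m}$, and it determines $\bchi$ up to order. Let $\mathrm{pr}_{\bchi}$ be the projection onto it.

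The modulus of $\langle\rho(h)v_{\bchi},z'\rangle$ is right $B^-$-invariant, so its mean square over $\SL_m(\F_q)$ equals that over $H(\F_q)$. By Schur orthogonality this is
\[
\|v_{\bchi}\|^2\|\mathrm{pr}_{\bchi}z'\|^2/\dim\sigma_{\bchi}\ll q^m\|\mathrm{pr}_{\bchi}z'\|^2.
\]
Tuples in different classes restrict differently to the diagonal torus of $\SL_m(\F_q)$, so their matrix coefficients are orthogonal. Within a class we use Cauchy--Schwarz and \eqref{classes}. This gives
\[
\langle\mathsf Az',z'\rangle\ll\nu q^m\sum_{\bchi}\|\mathrm{pr}_{\bchi}z'\|^2\leq m!\,\nu q^m\|z'\|^2.\qedhere
\]
\end{proof}

Thus a fixed multiple $a$ of $\mathsf A/(\nu q^m)$ has $\|a\|\leq1$ and $\|a\|_2^2\leq\tr a\ll q^{d-1}$. Corollary~\ref{restrict} applies to it.

\subsection{The proof of Theorem~\ref{main}}
Fix $t_0\in\R$, and take $\delta$ and $Q$ from Corollary~\ref{restrict}. We view a Dirichlet character as an idele class character with $\chi_p(p)=\chi(p)$ for $p\neq q$. Then $\chi_q(q)=1$, and $\chi_q=\bar\chi$ on $\Z_q^*$.

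\smallskip\noindent\emph{The archimedean vector.} The Kirillov model of $\pi_\infty$ contains $C_c^\infty(N_H\backslash H,\psi)$ \cite[Proposition 5]{Ja}. Fix $W_0$ in this space, supported close to $N_H(\R)$, nonnegative on the lower triangular group, and with $W_0(1)>0$. Let $\xi$ have Kirillov function $W_0|\det|^{-it_0}$. By the closed graph theorem, $\cS(\xi)\ll(1+|t_0|)^A$.

\smallskip\noindent\emph{A function of small norm.} Put
\[
\tilde u(s)=\frac{Q^s-Q^{-s}}{s}\,e^{s^2},\qquad u(x)=\frac1{2\pi i}\int_{(0)}\tilde u(s)x^s\,ds.
\]
Then $u$ is a Gaussian smoothing of the indicator of $[1/Q,Q]$, and $u(x)\ll\min(1,Qx,Q/x)$. On $H(\Q)\backslash H(\mathbb A)$ consider the rapidly decreasing function
\[
F(h)=\varphi_{\xi,v\otimes v_0}(h)\,u(|\det h|)\,\frac1{q-1}\sum_{\eta\bmod q}\eta(\det h).
\]
Write $h=h_\infty k$ with $h_\infty\in\GL_m^+(\R)$ and $k\in H(\widehat\Z)$. The last factor is the indicator of $\det k_q\equiv1\pmod q$, and $v_0$ is fixed by $k$. By the definition of $\mathsf A$ and Corollary~\ref{restrict},
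\begin{equation}\label{Fnorm}
\|F\|^2\ll q^{d-1}\int|u(\det h)|^2\langle\mathsf A\Phi_\xi(h),\Phi_\xi(h)\rangle\,dh\ll\nu q^{d+m-1-\delta}(1+|t_0|)^A.
\end{equation}

\smallskip\noindent\emph{Eisenstein series.} For $t\in\R^m$, induce $\bigotimes\chi_j|\cdot|^{it_j}$ unitarily from the upper triangular group $B_H$. Let $w_0$ be the long Weyl element of $H$. Choose a vector $\phi=\bigotimes\phi_p$ of norm $\asymp1$ as follows.
\begin{itemize}
\item For $p\neq q$, take the spherical vector with $\phi_p(1)=1$.
\item Let $\phi_q$ be right $H(q)$-invariant and supported on $B_Hw_0H(q)$, with $\phi_q(w_0)=q^{(d-m)/2}$.
\item Let $\phi_\infty$ be supported on the big cell and equal on $w_0N_H(\R)$ to a fixed bump function $\beta\geq0$ concentrated near the identity.
\end{itemize}
Let $E_{\bchi,t}$ be the Eisenstein series of $\phi$. Bessel's inequality for Langlands' spectral decomposition \cite{Ar} gives
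\begin{equation}\label{bessel}
\sum_{\bchi}\int_{\R^m}\Big|\int F\,E_{\bchi,t}\Big|^2dt\ll\|F\|^2.
\end{equation}

\smallskip\noindent\emph{The local integrals.} The integral of $\varphi_{\xi,v\otimes v_0}E_{\bchi,t}\,\eta(\det)|\det|^s$ unfolds to a product of local Rankin--Selberg integrals. In these, $E_{\bchi,t}$ is replaced by the Jacquet integrals $W_p'(h)=\int\phi_p(w_0xh)\psi_p(x)\,dx$.

We use the Casselman--Shalika formula, and the fact that the newvector computes the $L$-factor against a spherical Whittaker function \cite{JPSS}. The primes $p\neq q$ then contribute
\[
\mathcal L^{-1}\prod_jL^{(q)}(\tfrac12+s+it_j,\pi\otimes\chi_j\eta),\qquad\mathcal L=\prod_{i<j}L^{(q)}(1+it_i-it_j,\chi_i\bar\chi_j).
\]

At $q$, let $\delta_H$ be the modulus character of $B_H$. The support in Lemma~\ref{support} has volume $\mathsf v\asymp\delta_H(a_q)^{-1}q^{-d}$, and $|W_z(a_q)|=\mathsf v^{-1/2}$. For $x\in N_H(\Q_q)$ we have $\phi_q(w_0x)=0$ unless $x\in H(q)$. Conjugating the variable by $a_q$ therefore gives
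\[
|W_q'(a_q)|=\delta_H(a_q)^{1/2}q^{-(d-m)/2}.
\]
For $b\in B^-$ we have $W_q'(a_qb)=W_q'(a_q)\prod_j\bar\chi_{m+1-j}(b_{jj})$. Summing over $b$, the local integral is
\[
\mathsf v\,W_z(a_q)W_q'(a_q)\,|B^-|\,q^{ds}c(\bchi\eta)=\zeta\,q^{ds}c(\bchi\eta).
\]
Here $|\zeta|\asymp q^{m/2}$, and $\zeta$ does not depend on $\eta$ or $s$.

At infinity the integral is $\int_HW_0(h)\phi_\infty(w_0h)|\det h|^{s-it_0}dh$. Write $h=bx$ with $b$ lower triangular and $x\in N_H(\R)$. Both factors are close to the identity on the support, so the parities of the characters play no role. The integral is
\[
\Psi(t,s)=\iint W_0(bx)\beta(x)\prod_jb_{jj}^{\,s+i(t_{m+1-j}-t_0)}\,d\mu(b)\,dx
\]
for a fixed positive measure $\mu$. It is entire in $s$ and bounded on vertical strips. If $\beta$ is sufficiently concentrated, then $|\Psi(t,0)|\gg1$ on a box $\mathcal B=\{\max|t_j-t_0|\leq c_0\}$, where $0<c_0\leq\frac12$ is fixed.

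Altogether $\int FE_{\bchi,t}=\zeta(q-1)^{-1}\mathcal L^{-1}I_{\bchi}(t)$, where
\[
I_{\bchi}(t)=\frac1{2\pi i}\int_{(0)}\tilde u(s)q^{ds}\Psi(t,s)\sum_\eta\prod_jc(\chi_j\eta)L^{(q)}(\tfrac12+s+it_j,\pi\otimes\chi_j\eta)\,ds.
\]

\smallskip\noindent\emph{Summing over the classes.} The integral $I_{\bchi}$ depends only on the class of $\bchi$, and each class occurs $q-1$ times in \eqref{bessel}. Put $\Pi(t)=\prod_{i<j}|t_i-t_j|^2$. The standard bound for Dirichlet $L$-functions on the line $\Re s=1$ gives $|\mathcal L|^{-2}\gg q^{-\varepsilon}\Pi(t)$ on $\mathcal B$. By \eqref{Fnorm} and \eqref{bessel},
\[
\sum_{\text{classes}}\int_{\mathcal B}|I_{\bchi}(t)|^2\,\Pi(t)\,dt\ll\nu q^{d-\delta+\varepsilon}(1+|t_0|)^A.
\]
Only $O(1/\nu)$ classes contribute. By Cauchy--Schwarz, the same bound without the factor $\nu$ holds for the weighted mean square of
\[
\sum_{\text{classes}}I_{\bchi}(t)=\frac1{2\pi i}\int_{(0)}\tilde u(s)q^{ds}\Psi(t,s)\prod_jL_K(\tfrac12+s+it_j)\,ds.
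\]

Move the contour to $\Re s=\sigma_0$, and then move the term with $Q^s$ to $\Re s=-\sigma_0$. Since $d=mn/2$, the bound \eqref{convex} shows that the last expression equals
\[
\Psi(t,0)\prod_jL_K(\tfrac12+it_j)+O\big(Q^{-\sigma_0}q^{d/2+\varepsilon}(1+|t_0|)^A\big).
\]
Hence, with $\delta_1=\sigma_0\delta$,
\begin{equation}\label{meanvalue}
\int_{\mathcal B}\prod_j|L_K(\tfrac12+it_j)|^2\,\Pi(t)\,dt\ll q^{d-\delta_1}(1+|t_0|)^A.
\end{equation}

\smallskip\noindent\emph{The pointwise bound.} By \eqref{convex} and Cauchy's formula, both $L_K$ and $L_K'$ are bounded at $\frac12+it$, for $|t-t_0|\leq1$, by some $M_0\asymp q^{n/4+\varepsilon}(1+|t_0|)^A$. Write $|L_K(\frac12+it_0)|=rM_0$ with $r\leq1$. Then $|L_K(\frac12+it)|\geq rM_0/2$ for $|t-t_0|\leq c_0r$.

The left side of \eqref{meanvalue} is therefore $\gg(rM_0)^{2m}r^{m^2}\gg r^{n^2-1}q^d$. It follows that
\[
r\ll q^{-\delta_1/(n^2-1)}(1+|t_0|)^A.
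\]
Taking $\varepsilon$ small proves Theorem~\ref{main}. \qed

\section{Examples}

\subsection{Kloosterman sums}\label{ex-kl}
Theorem~\ref{main} applies to $K(k)=\chi(f_1(k))e^{2\pi if_2(k)/q}$, where $f_1,f_2$ are rational functions of bounded degree. It also applies to the normalized hyper-Kloosterman sums $\mathrm{Kl}_r(\alpha k^{\pm1})$, uniformly in $\alpha\in\F_q^*$. Let $\epsilon(\chi)$ be the Gauss sum divided by $\sqrt q$. Since $\sum_\chi\epsilon(\chi)^r\chi(k)=(q-1)q^{-1/2}\mathrm{Kl}_r(k^{-1})$, we obtain for fixed $r\geq1$
\[
\frac1{q-1}\sum_{\chi\bmod q}\epsilon(\chi)^r\chi(\alpha)L^{(q)}(\tfrac12,\pi\otimes\chi)\ll q^{n/4-1/2-\delta}.
\]

Now let
\[
K_r(\mathbf a)=\sum_{x\in\GL_r(\F_q)}e^{2\pi i\tr(\mathbf ax+x^{-1})/q}
\]
be the matrix Kloosterman sum. The function $k\mapsto K_r(k\mathbf a)$ is algebraic, with complexity bounded in terms of $r$. For invertible regular semisimple $\mathbf a$ it is bounded by $2^rq^{r^2/2}$ \cite{ET}. Corollary~\ref{sums} gives
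\[
\sum_{q\nmid k}\lambda_\pi(k)K_r(k\mathbf a)V(k/X)\ll q^{r^2/2}X^{1/2}q^{n/4-\delta}.
\]

Matrix Kloosterman sums are also present in the proof. The class function $K_m$ is the convolution square of $e^{2\pi i\tr(\cdot)/q}$. By Kondo's formula \cite{Ko}, the operator $\sum_hK_m(h)\rho(h)^{-1}$ multiplies $v_{\bchi}$ by a fixed constant times $\prod_j\epsilon(\bar\chi_j)^2$. Up to a scalar, it therefore carries the test vector for the indicator of $k\equiv1$ to the test vector for $\mathrm{Kl}_2$.

\subsection{Subvarieties of the flag variety}
Let $Y$ be a proper closed subvariety of the flag variety, defined by boundedly many equations of bounded degree. Taking $a=1_Y$ in Theorem~\ref{nonconc} gives
\[
\sum_{x\in Y(\F_q)}\|\Phi_\xi(g)(x)\|^2\ll q^{-2\delta}
\]
for fixed $\xi$ and $g$, uniformly in the coefficients of the equations.

\subsection{Two questions}
Our argument uses the algebraicity of $K$ at every step of the induction. Does Theorem~\ref{main} hold for all $K$ with $\sum|K(x)|^2\leq q$? By duality this asks for a power saving over $q^{n/2}$ in the second moment of $L(\frac12,\pi\otimes\chi)$ over the characters modulo $q$.

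It would also be interesting to determine the exceptional cosets of Proposition~\ref{overlap} explicitly for the operator $\mathsf A$, in the spirit of \cite{ET}. A direct bound for the operator norms of its overlaps would remove the induction and should give a far better value of $\delta$.

\end{document}
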